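\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage[all]{xy}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fct}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\B}{\mathcal{B}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\bS}{\mathbf{\Sigma}}
\newcommand{\bP}{\mathbf{\Pi}}
\newcommand{\bD}{\mathbf{\Delta}}
\newcommand{\res}{{\upharpoonright}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\dist}{dist}

\title{Tagged Trees and the Isomorphism Problem for the Baire Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Banach spaces $\B_\alpha[0,1]$ of bounded functions of Baire class $\alpha$, for $1\le\alpha<\omega_1$, are pairwise non-isomorphic. In fact, none of them is isomorphic to a complemented subspace of another. We also show that Lebesgue measure has no lifting whose values are Borel sets of bounded class, which answers a question of A.~H.~Stone. Both results are theorems of \textsf{ZFC}, and both follow from the fact that no bounded operator from $\B_{\alpha+1}(2^\omega)$ to $\B_\alpha(2^\omega)$ fixes every continuous function. To prove this we combine a variant of Steel's tagged tree forcing with a notion of stability under retagging adapted from work of Schweber.
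\end{abstract}

\maketitle

\section{Introduction}

Start with the continuous functions on $[0,1]$, take bounded pointwise limits $\alpha$ times, and regard the resulting class $\B_\alpha$ simply as a Banach space under the supremum norm. Lebesgue showed that new functions appear at every countable stage. A larger Banach space may well be isomorphic to a smaller one, however, and so one is led to ask:
\[\text{``Does the Banach space $\B_\alpha$ remember the ordinal $\alpha$?''}\]

The main results on this question date from the early 1970s. Bade \cite{Bad73} proved that $\B_\alpha$, in its natural position, is not complemented in $\B_{\alpha+1}$. Distinct Baire classes are not isometric (see \cite{Das74} and \cite{Jay74}). For isomorphism, Dashiell \cite{Das74} separated the two ends of the hierarchy from the rest: $\B_1$ is isomorphic to no later class, and the space of all bounded Borel functions to no earlier one. The classes in between have remained undistinguished, beginning with $\B_2$ and $\B_3$; see \cite{DDLS16} for a modern account. Our first theorem settles all of the remaining cases.

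\begin{thm}\label{Iso}
Let $X$ and $Y$ be Polish spaces with $X$ uncountable, and let $1\le\alpha,\beta<\omega_1$. If $\B_\beta(X)$ is isomorphic to a complemented subspace of $\B_\alpha(Y)$, then $\alpha=\beta$.
\end{thm}

A second old problem turns out to have the same core. A \emph{Borel lifting} of Lebesgue measure chooses a Borel representative for each element of the measure algebra, in a way which respects the finite Boolean operations. Von Neumann and M.~H.~Stone \cite{vNS35} obtained one from the continuum hypothesis, and Shelah \cite{She83} showed that consistently there is none. The construction from the continuum hypothesis places no countable bound on the classes of the sets it chooses, and A.~H.~Stone asked whether a lifting with such a bound can exist (see \cite[535Z]{Fre08}). It cannot, and the reason has nothing to do with measure.

\begin{thm}\label{Lift}
Let $X$ be a Polish space, let $I$ be a $\sigma$-ideal of Borel subsets of $X$ which contains all singletons but not $X$, and let $1\le\alpha<\omega_1$.
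\begin{enumerate}
\item There is no bounded linear operator $\Lambda$ from the bounded Borel functions on $X$ into $\B_\alpha(X)$ such that $\{x:\Lambda f(x)\ne f(x)\}\in I$ for all $f$.
\item There is no Boolean homomorphism $\theta$ from the algebra of Borel subsets of $X$ to itself such that $\theta(A)\in\bS^0_\alpha$ and $\theta(A)\triangle A\in I$ for all $A$.
\end{enumerate}
\end{thm}

Our method comes from an unrelated subject. To separate open from clopen determinacy for games on the reals, Schweber \cite{Sch15} uses a version of Steel's tagged tree forcing \cite{Ste78} to add a game together with hidden tags which explain how to win it. He measures the complexity of an object by its \emph{stability}, that is, by how much of the tagging can be altered without disturbing it. Each step of a transfinite recursion costs only a bounded amount of stability, while a winning strategy for the generic game is not stable at all.

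This way of measuring complexity suits our problems, because it asks nothing about how an object was produced. An isomorphism or a lifting may be built by a wild use of the axiom of choice, but if its values have low Baire class then they are stable. We show that an operator which lowers Baire class, and fixes the continuous functions, can be made to carry out the recursion which finds the winner of a generic clopen game. One of its values then reveals a tag which no function of that class can see. The main difficulty is that the recursion uses countable unions, while the operator respects only finite ones. We overcome this by discarding moves from the game, in a way which preserves genericity.

In section 2 we isolate the operators in question, which we call \emph{lowering} operators, and give two ways of producing them. Section 3 contains the forcing argument, which shows that they do not exist and completes the proof of Theorem \ref{Lift}. In section 4 we deduce Theorem \ref{Iso}, and section 5 lists some questions which we leave open. The results depend on each other as follows:
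\[\xymatrix@C=0.5em{
 & \text{no lowering operators (\ref{Main})}\ar@{=>}[dl]\ar@{=>}[dr] & \\
\text{liftings (\ref{Lift})} & & \text{separable kernels (\ref{Sep})}\ar@{=>}[d]\\
 & & \text{isomorphisms (\ref{Iso})}
}\]

\subsection{Background and Conventions}

Our reference for descriptive set theory is \cite{Kec95}. All forcing in this paper is phrased in terms of Baire category. A \emph{Cantor set} is a space homeomorphic to $2^\omega$.

Scalars are real, and \emph{operator} means bounded linear operator. For $X$ Polish, $\B_0(X)$ is the space of bounded continuous functions. For $\alpha>0$, $\B_\alpha(X)$ consists of the pointwise limits of uniformly bounded sequences from $\bigcup_{\beta<\alpha}\B_\beta(X)$. For $L$ compact and metrizable we write $C(L)$ for $\B_0(L)$, and we identify its dual with the space $M(L)$ of signed Borel measures under the total variation norm. A set of measures is called \emph{separable} if it is separable in this norm.

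\begin{fct}\label{DST}
Let $X$ be Polish and $\alpha<\omega_1$.
\begin{enumerate}
\item A bounded function is in $\B_\alpha(X)$ if and only if the preimage of every open set is $\bS^0_{\alpha+1}$.
\item Given countably many functions in $\B_\alpha(X)$, there is a finer Polish topology on $X$, all of whose open sets are $\bS^0_{\alpha+1}$ in the original topology, which makes them continuous.
\item Given countably many Borel maps from $X$ to Polish spaces, every uncountable Borel subset of $X$ contains a Cantor set on which they are all continuous.
\end{enumerate}
\end{fct}

For (1) see \cite[24.3, 24.10]{Kec95}. Part (2) follows from (1) and \cite[22.18]{Kec95}, since each $\bS^0_{\alpha+1}$ set with $\alpha\geq 1$ is a countable union of $\bD^0_{\alpha+1}$ sets. For (3), take a Cantor set in a finer Polish topology which makes the set closed and the maps continuous. Here and below we use the fact that a compact set in a finer topology inherits the same topology from the original space.

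We need three further classical results. They are used for Theorem \ref{Iso} only.

\begin{fct}[Rosenthal \cite{Ros72}]\label{Ros}
Let $L$ be compact and metrizable, and let $R$ be an operator from $C(L)$ to a Banach space. If $R^*$ has nonseparable range, then $R$ is an isomorphic embedding on some subspace isomorphic to $C(2^\omega)$.
\end{fct}

\begin{fct}[Pe{\l}czy\'nski \cite{Pel68}]\label{Pel}
In a separable Banach space, every subspace isomorphic to $C(2^\omega)$ contains a further such subspace which is complemented in the whole space.
\end{fct}

\begin{fct}[Dugundji \cite{Dug51}]\label{Dug}
Let $L$ be a nonempty closed subset of a compact metric space $\Omega$. There are a countable, locally finite, continuous partition of unity $(\varphi_k)$ on $\Omega\setminus L$ and points $l_k\in L$ such that the formula
\[E_Lf=f\ \text{ on }L,\qquad E_Lf=\sum_kf(l_k)\varphi_k\ \text{ on }\Omega\setminus L\]
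sends $C(L)$ into $C(\Omega)$.
\end{fct}

Note that $E_Lf$ makes sense for every bounded function $f$ on $L$. It has the same norm as $f$, and it is always continuous on $\Omega\setminus L$.

\section{Operators which lower Baire class}

In this section we show that two apparently different kinds of operator, those with nonseparable kernel (2.1) and those which come from liftings (2.2), lead to the same object.

\begin{defn}
Let $\alpha<\omega_1$. An \emph{$\alpha$-lowering operator} is an operator
\[R\colon\B_{\alpha+1}(K)\to\B_\alpha(K),\]
where $K$ is a Cantor set, such that $Rf=f$ for all $f\in C(K)$.
\end{defn}

A projection of $\B_{\alpha+1}(K)$ onto $\B_\alpha(K)$ would be an example. The definition demands much less than this, since it says nothing about the value of $R$ at any discontinuous function beyond its class.

\subsection{Kernels}

\begin{defn}
Let $L$ be compact and metrizable, and let $R$ be an operator from a space of bounded functions containing $C(L)$ to a space of bounded functions on $X$. The \emph{kernel} of $R$ is the family of measures $\rho_x\in M(L)$, $x\in X$, given by
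\[\int f\,d\rho_x=Rf(x)\qquad(f\in C(L)).\]
\end{defn}

We use the word in the sense of integral operators, and never for a null space. The displayed formula need not hold for discontinuous $f$. It does, however, give a canonical way to extend an operator defined only on continuous functions.

\begin{lem}\label{Hat}
Let $L,L'$ be compact and metrizable. For each $\alpha<\omega_1$, every operator $J\colon C(L)\to C(L')$ extends to an operator $\hat J\colon\B_\alpha(L)\to\B_\alpha(L')$.
\end{lem}

\begin{proof}
Let $(\rho_x)$ be the kernel of $J$, and put $\hat Jf(x)=\int f\,d\rho_x$. Then $\|\hat Jf\|\le\|J\|\|f\|$. By dominated convergence and induction on $\alpha$, $\hat J$ maps $\B_\alpha(L)$ into $\B_\alpha(L')$.
\end{proof}

\begin{lem}\label{Kernel}
Let $L$ be compact and metrizable and let $X$ be Polish. If some operator $R\colon\B_{\alpha+1}(L)\to\B_\alpha(X)$ has nonseparable kernel, then there is an $\alpha$-lowering operator.
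\end{lem}

\begin{proof}
Let $(\rho_x)$ be the kernel, and put $d(x,y)=\|\rho_x-\rho_y\|$. Since $C(L)$ is separable, there is a finer Polish topology $\tau$ on $X$ in which $Rf$ is continuous for every $f\in C(L)$. Then $d$ is lower semicontinuous for $\tau\times\tau$.

By nonseparability, there is $\epsilon>0$ such that $X$ is not covered by countably many sets of $d$-diameter at most $\epsilon$. Remove from $X$ all basic $\tau$-open sets which are so covered. What remains is a nonempty $\tau$-closed set, each of whose nonempty relatively open subsets has $d$-diameter greater than $\epsilon$. By lower semicontinuity, each such subset has nonempty relatively open subsets $U_0,U_1$ with $d>\epsilon$ on $U_0\times U_1$. The usual Cantor scheme now gives a Cantor set $P$ in $(X,\tau)$ such that $d(x,y)>\epsilon$ for all distinct $x,y\in P$.

Define $R_0\colon C(L)\to C(P)$ by $R_0f=Rf\res P$. The range of $R_0^*$ contains $\rho_x$ for each $x\in P$, so it is nonseparable. By Facts \ref{Ros} and \ref{Pel}, $R_0$ maps some copy of $C(2^\omega)$ isomorphically onto a complemented subspace of $C(P)$. Hence there are operators
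\[J\colon C(2^\omega)\to C(L)\quad\text{and}\quad Q\colon C(P)\to C(2^\omega)\]
such that $QR_0J$ is the identity. By Lemma \ref{Hat}, $f\mapsto\hat Q((R\hat Jf)\res P)$ is an $\alpha$-lowering operator.
\end{proof}

\subsection{Liftings}

\begin{lem}\label{LiftRed}
If either part of Theorem \ref{Lift} fails for $\alpha$, then there is an $\alpha$-lowering operator.
\end{lem}

\begin{proof}
Suppose that $\theta$ is a counterexample to (2). The assignment $1_A\mapsto1_{\theta(A)}$ extends to a linear map of norm one from the simple Borel functions into $\B_\alpha(X)$, and then by continuity to all bounded Borel functions. Since $I$ is a $\sigma$-ideal, this extension is a counterexample to (1).

So suppose that $\Lambda$ is a counterexample to (1). Since $X$ is uncountable, there is a Borel bijection $e\colon X\to2^\omega$. Since $C(2^\omega)$ is separable, there is a single set $X_0\in I$ such that
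\[\Lambda(g\circ e)=g\circ e\ \text{ on }X\setminus X_0,\qquad\text{for all }g\in C(2^\omega).\]
The Borel set $X\setminus X_0$ is uncountable, so it contains a Cantor set $K$ on which $e$ is continuous. Let $r\colon2^\omega\to e[K]$ be a continuous retraction, and let
\[h=(e\res K)^{-1}\circ r\circ e.\]
Then $h\colon X\to K$ is Borel and is the identity on $K$. If $f\in C(K)$, then $f\circ h$ has the form $g\circ e$ with $g$ continuous. So $f\mapsto\Lambda(f\circ h)\res K$ is an $\alpha$-lowering operator.
\end{proof}

\section{Ruling out lowering operators}

This section is devoted to the following theorem.

\begin{thm}\label{Main}
For each $\alpha<\omega_1$, there is no $\alpha$-lowering operator.
\end{thm}

Here is the idea. Take a well-founded tree of rank $\alpha+1$. A set $x$ of terminal nodes determines a clopen game: the players take turns moving from a node to one of its children, and the player who is to move at a terminal node loses just when that node is in $x$. A nonterminal node is then lost, for the player to move, just when none of its children is. We tag each node with its status. In a generic tagging, a $\bS^0_\delta$ property of $x$ is insensitive to the tags of rank $\delta$ and above. In particular, no function in $\B_\alpha$ can tell who wins from the root.

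A lowering operator $R$ gives, for each $x$, a finitely additive measure $m_x(E)=R1_E(x)$. We think of $m_x$ as an opinion about $x$. This opinion is correct about the terminal nodes, because $R$ fixes the continuous functions. If it were correct about the root, we would have our contradiction. But $m_x$ may believe that some child of a node is lost, while denying this of each particular child. Almost disjoint sets of children share only a bounded amount of such error between them, so one of these sets is generically free of it. We keep those children, discard the others, and continue up the tree.

\bigskip

Fix $\alpha$, and let $\gamma=\alpha+1$. Fix a well-founded tree $W\subseteq\omega^{<\omega}$ whose root $\langle\rangle$ has rank $\gamma$, such that each nonterminal node $\sigma$ has all of the children $\sigma n$, $n\in\omega$, and
\[\rk(\sigma0)\le\rk(\sigma1)\le\cdots,\qquad\rk(\sigma)=\sup_n\,(\rk(\sigma n)+1).\]
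Such trees exist by induction on the rank. Let $W_0$ be the set of terminal nodes. We identify subsets of a countable set with their characteristic functions, so that $K=2^{W_0}$ is a Cantor set.

\begin{defn}
The \emph{family} of a nonterminal node $\sigma$ consists of $\sigma$ and its children. Two distinct nodes are \emph{neighbors} if they lie in a common family. A \emph{tagging} is a set $Z\subseteq W$ which contains no two neighbors, and it is \emph{exact} if it meets every family.

A set $N\subseteq W$ is \emph{ample} if it contains the root and infinitely many children of each nonterminal node of $W$. For $N$ ample, $H(N)$ is the compact subspace of $2^W$ consisting of all taggings $Z\subseteq N$.
\end{defn}

An exact tagging $Z$ is the set of lost nodes in the game given by $Z\cap W_0$, and in this game winning moves are unique. The set $N$ specifies which moves are allowed to be the winning ones.

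For a finite partial function $p\colon W\to2$, let $[p]$ be the set of elements of $2^W$ which extend $p$. We call $p$ an \emph{$N$-condition} if $[p]$ meets $H(N)$, or equivalently if $p^{-1}(1)\in H(N)$. As a forcing notion, this is a relative of Steel's \cite{Ste78}. The use of a fixed tree with nondecreasing ranks, and the finiteness observation in Lemma \ref{Retag} below, come from Miller's $\alpha$-forcing \cite{Mil79}.

\begin{lem}\label{Exact}
If $N$ is ample, then the exact taggings are comeager in $H(N)$.
\end{lem}

\begin{proof}
The set of taggings which meet the family of $\sigma$ is open. To see that it is dense, let $p$ be an $N$-condition such that $p^{-1}(1)$ misses this family. Choose a child $\sigma n\in N$ such that neither it nor any of its children is in $\dom(p)$. Then $p^{-1}(1)\cup\{\sigma n\}$ is in $[p]\cap H(N)$.
\end{proof}

The next definition is the counterpart of the stable names of \cite{Sch15}.

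\begin{defn}
Let $N$ be ample and let $\delta$ be an ordinal. For $Z,Z'\in H(N)$, we write $Z\approx_\delta Z'$, and call $Z'$ a \emph{$\delta$-retagging} of $Z$, if they contain the same nodes of rank less than $\delta$. A subset of $H(N)$ is \emph{$\delta$-stable} if it differs by a meager set from an open subset of $H(N)$ which is closed under $\delta$-retagging.
\end{defn}

The $\delta$-stable sets are closed under countable unions, and they are $\delta'$-stable for all $\delta'\ge\delta$. Taking a complement costs one level:

\begin{lem}[Retagging]\label{Retag}
The complement in $H(N)$ of a $\delta$-stable set is $(\delta+1)$-stable.
\end{lem}

\begin{proof}
Let $O\subseteq H(N)$ be open and closed under $\delta$-retagging. The complement of $O$ differs from its interior by a nowhere dense set, so it suffices to show that this interior is closed under $(\delta+1)$-retagging.

A node $\tau$ of rank greater than $\delta$ has only finitely many neighbors of rank less than $\delta$. Indeed, its parent and its later siblings have rank at least $\rk(\tau)$, and all but finitely many of its children have rank at least $\delta$.

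Now let $p$ be an $N$-condition with $[p]\cap O=\emptyset$. Form $p^\delta$ by restricting $p$ to the nodes of rank at most $\delta$, and then assigning $0$ to each node of rank less than $\delta$ which has a neighbor $\tau$ with $p(\tau)=1$ and $\rk(\tau)>\delta$. Then $p^\delta$ is a finite partial function, $[p]\cap H(N)\subseteq[p^\delta]$, and $[p^\delta]\cap H(N)$ is closed under $(\delta+1)$-retagging. It remains to show that $[p^\delta]\cap O=\emptyset$.

Suppose that $Z\in[p^\delta]\cap O$, and let
\[Z'=\{\rho\in Z:\rk(\rho)<\delta\}\cup p^{-1}(1).\]
Consider $\rho\in Z$ of rank less than $\delta$ and $\tau\in p^{-1}(1)$. If $\rk(\tau)\le\delta$, then $\tau\in Z$, so $\rho$ and $\tau$ are not neighbors. If $\rk(\tau)>\delta$, they are not neighbors either, since otherwise $p^\delta(\rho)=0$. So $Z'\in H(N)$. Since $Z$ agrees with $p$ at ranks at most $\delta$, we have $Z'\in[p]$ and $Z'\approx_\delta Z$. Thus $Z'\in[p]\cap O$, a contradiction.
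\end{proof}

\begin{lem}\label{Stable}
Let $N$ be ample.
\begin{enumerate}
\item If $1\le\delta<\omega_1$ and $B\subseteq K$ is $\bS^0_\delta$, then $\{Z\in H(N):Z\cap W_0\in B\}$ is $\delta$-stable.
\item The set $\{Z\in H(N):\langle\rangle\in Z\}$ is not $\gamma$-stable.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is clear for $\delta=1$. For $\delta>1$, the set $B$ is a countable union of complements of sets $B_k\in\bS^0_{\delta_k}$ with $1\le\delta_k<\delta$, so the claim follows by induction from Lemma \ref{Retag}.

The set in (2) is clopen and nonempty. Suppose that it differs by a meager set from an open set $O$ which is closed under $\gamma$-retagging. Pick $Z\in O$. Then $Z\setminus\{\langle\rangle\}\in O$ as well. So $\{Z\in O:\langle\rangle\notin Z\}$ is nonempty, open and meager, which is impossible.
\end{proof}

We now turn to the other half of the argument. Suppose, for the rest of the proof, that $R\colon\B_{\alpha+1}(K)\to\B_\alpha(K)$ is an $\alpha$-lowering operator. For $x\in K$ and $E\in\bD^0_{\gamma+1}(K)$, put
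\[m_x(E)=R1_E(x).\]
Each $m_x$ is finitely additive, and $m_x(E)$ is a Borel function of $x$. Applying $R$ to sums $\sum_i\pm1_{E_i}$, we see that
\begin{equation}\label{Var}
\sum_i|m_x(E_i)|\le\|R\|\qquad\text{whenever the $E_i$ are pairwise disjoint.}
\end{equation}

Enumerate the nonterminal nodes without repetition as $(\sigma_\xi)_{\xi<\eta}$, where $\eta<\omega_1$, so that their ranks are nondecreasing. For $\xi\le\eta$ let $W_\xi=W_0\cup\{\sigma_\zeta:\zeta<\xi\}$. All children of $\sigma_\xi$ lie in $W_\xi$.

\begin{defn}\label{Thinning}
A \emph{thinning} of length $\xi\le\eta$ is a sequence $(A_\zeta)_{\zeta<\xi}$ of infinite subsets of $\omega$. It determines the ample set
\[N_\xi=W\setminus\{\sigma_\zeta n:\zeta<\xi,\ n\notin A_\zeta\}.\]
It also determines sets $E_\rho\subseteq K$ for $\rho\in W_\xi$, by recursion. If $\rho$ is terminal, then $E_\rho=\{x:\rho\in x\}$. If $\sigma=\sigma_\zeta$, then
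\[D_{\zeta,n}=E_{\sigma n}\setminus\bigcup_{k<n}E_{\sigma k}\qquad\text{and}\qquad E_\sigma=K\setminus\bigcup_{n\in A_\zeta}D_{\zeta,n}.\]
We write $\A_\xi$ for the countable algebra of subsets of $K$ generated by $\{E_\rho:\rho\in W_\xi\}$.
\end{defn}

The sets $D_{\zeta,n}$, $n\in\omega$, are pairwise disjoint members of $\A_\zeta$, and they depend only on the part of the thinning before $\zeta$. By induction, they are $\bD^0_{\rk(\sigma_\zeta)}$. Any union of them is therefore $\bS^0_{\rk(\sigma_\zeta)}$, and $E_{\sigma_\zeta}$ is $\bP^0_{\rk(\sigma_\zeta)}$. Since all ranks are at most $\gamma$, every set to which we apply $m_x$ below is $\bD^0_{\gamma+1}$.

\begin{defn}
Given a thinning of length $\xi$ and an ordinal $\zeta<\xi$, a point $x\in K$ is \emph{additive at $\zeta$} if
\[m_x(C\setminus E_{\sigma_\zeta})=\sum_{n\in A_\zeta}m_x(C\cap D_{\zeta,n})\qquad\text{for all }C\in\A_\zeta.\]
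The thinning is \emph{good} if, for comeager many $Z\in H(N_\xi)$, the point $Z\cap W_0$ is additive at every $\zeta<\xi$.
\end{defn}

We want a good thinning of length $\eta$. As the thinning grows the space $H(N_\xi)$ shrinks, and after infinitely many steps it may be nowhere dense in the earlier spaces. So we must take care not to lose the comeager sets which we have already obtained. The successor step below uses almost disjoint sets in the manner of Whitley's proof that $c_0$ is not complemented in $\ell^\infty$ \cite{Whi66}.

\begin{lem}[Thinning]\label{Extend}
Let $\xi\le\xi'\le\eta$. Suppose we are given a good thinning of length $\xi$, a finite set $F\subseteq N_\xi$, and a set $G\subseteq2^W$ which is comeager in $H(N_\xi)$. Then the thinning extends to a good thinning of length $\xi'$ such that $F\subseteq N_{\xi'}$ and $G$ is comeager in $H(N_{\xi'})$.
\end{lem}

\begin{proof}
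We argue by induction on $\xi'$. There is nothing to prove if $\xi'=\xi$.

\medskip

\emph{Case 1: $\xi'>\xi$ is a successor.} By the induction hypothesis we may assume that $\xi'=\xi+1$. Write $\sigma=\sigma_\xi$ and $D_n=D_{\xi,n}$. For $x\in K$, $C\in\A_\xi$ and $A\subseteq\omega$, let
\[s_x(C,A)=m_x\Big(C\cap\bigcup_{n\in A}D_n\Big)-\sum_{n\in A}m_x(C\cap D_n).\]
The series converges absolutely by \eqref{Var}. The quantity $s_x(C,A)$ is a Borel function of $x$, and it is unaffected by finite changes to $A$. Finitely many almost disjoint sets can be made disjoint by finite changes, so \eqref{Var} gives
\begin{equation}\label{Sing}
\sum_i|s_x(C,A^i)|\le2\|R\|\qquad\text{whenever the $A^i$ are pairwise almost disjoint.}
\end{equation}

Fix an uncountable almost disjoint family of infinite subsets of $\omega$. We claim that it has a member $A$ such that, for comeager many $Z\in H(N_\xi)$,
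\begin{equation}\label{Zero}
s_{Z\cap W_0}(C,A)=0\qquad\text{for all }C\in\A_\xi.
\end{equation}
Suppose not. By the Baire property, for each member $A$ there are $C\in\A_\xi$, an integer $k\ge1$ and an $N_\xi$-condition $p$ such that $|s_{Z\cap W_0}(C,A)|>1/k$ for comeager many $Z\in[p]\cap H(N_\xi)$. There are only countably many triples $(C,k,p)$, so one triple works for infinitely many members $A^0,A^1,\dots$. By the Baire category theorem a single $Z$ satisfies the inequality for all of the $A^i$, contradicting \eqref{Sing}.

Take $A$ as in the claim, and set $A_\xi=A\cup\{n:\sigma n\in F\}$. Then $F\subseteq N_{\xi+1}$. Since $A_\xi$ differs finitely from $A$, condition \eqref{Zero} says that $Z\cap W_0$ is additive at $\xi$. Consider
\[U=\{Z\in H(N_\xi):\sigma\in Z,\text{ or }\sigma n\in Z\text{ for some }n\in A_\xi\}.\]
This set is open in $H(N_\xi)$. It is contained in $H(N_{\xi+1})$, because a tagging has at most one node in the family of $\sigma$. It is dense in $H(N_{\xi+1})$, by Lemma \ref{Exact}. So every set which is comeager in $H(N_\xi)$ is comeager in $U$, and therefore in $H(N_{\xi+1})$. This applies to $G$, and also to the set of $Z$ such that $Z\cap W_0$ is additive at every $\zeta\le\xi$.

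\medskip

\emph{Case 2: $\xi'>\xi$ is a limit.} Choose $\xi=\xi_0<\xi_1<\cdots$ with supremum $\xi'$. We construct an increasing sequence of good thinnings of lengths $\xi_k$, an increasing sequence of finite sets $F_k\subseteq N_{\xi_k}$, and an increasing sequence of nonempty countable families $\mathcal O_k$ of open subsets of $2^W$, such that:
\begin{itemize}
\item each $O\in\mathcal O_k$ meets $H(N_{\xi_k})$ in a dense set; and
\item if $Z\in H(N_{\xi_k})\cap\bigcap\mathcal O_k$, then $Z\in G$ and $Z\cap W_0$ is additive at every $\zeta<\xi_k$.
\end{itemize}
We begin with the given thinning and $F_0=F$. A suitable $\mathcal O_0$ exists by hypothesis.

At step $k$ we attend to one pair $(O,p)$, where $O\in\mathcal O_k$ and $p\colon W\to2$ is a finite partial function. By the usual bookkeeping, we arrange that every such pair with $O\in\bigcup_j\mathcal O_j$ is attended to at some step. If $p$ is an $N_{\xi_k}$-condition, choose an $N_{\xi_k}$-condition $q\supseteq p$ with $[q]\subseteq O$, and let $F_{k+1}=F_k\cup q^{-1}(1)$. Otherwise let $F_{k+1}=F_k$. Now apply the induction hypothesis, with the finite set $F_{k+1}$ and the comeager set $\bigcap\mathcal O_k$, to get a good thinning of length $\xi_{k+1}$. The members of $\mathcal O_k$ are still dense in $H(N_{\xi_{k+1}})$. We obtain $\mathcal O_{k+1}$ by adding countably many open sets which witness that the new thinning is good.

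The union of these thinnings has length $\xi'$, and $N_{\xi'}=\bigcap_kN_{\xi_k}$ contains every $F_k$. Let $O\in\bigcup_j\mathcal O_j$, and let $p$ be an $N_{\xi'}$-condition. Then $p$ is an $N_{\xi_k}$-condition for all $k$. So when $(O,p)$ was attended to, we chose some $q\supseteq p$ with $[q]\subseteq O$, and $q$ is still an $N_{\xi'}$-condition. Thus $O$ is dense in $H(N_{\xi'})$. The intersection of all these sets $O$ is comeager in $H(N_{\xi'})$, and by the second requirement above this proves the lemma.
\end{proof}

Applying the lemma to the empty thinning, fix a good thinning of length $\eta$. We can now check that $R$ solves the generic game.

\begin{lem}\label{Solve}
Let $Z\in H(N_\eta)$ be exact, and suppose that $x=Z\cap W_0$ is additive at every $\zeta<\eta$. Then $m_x(E_\rho)=1_Z(\rho)$ for all $\rho\in W$.
\end{lem}

\begin{proof}
We show by induction on $\xi\le\eta$ that $m_x\res\A_\xi$ is a Boolean homomorphism into $\{0,1\}$, and that $m_x(E_\rho)=1_Z(\rho)$ for $\rho\in W_\xi$. Since $m_x$ is finitely additive and $m_x(K)=1$, the first assertion just says that $m_x$ takes only the values $0$ and $1$ on $\A_\xi$.

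The members of $\A_0$ are clopen, so $m_x(C)=1_C(x)$ for $C\in\A_0$. This gives the case $\xi=0$, and limit stages are immediate.

Suppose the claim holds for $\xi<\eta$, and let $\sigma=\sigma_\xi$. At most one child of $\sigma$ is in $Z$, so the induction hypothesis gives
\[m_x(C\cap D_{\xi,n})=m_x(C)\cdot1_Z(\sigma n)\qquad(C\in\A_\xi,\ n\in\omega).\]
If $\sigma\in Z$, then no child of $\sigma$ is in $Z$, and additivity at $\xi$ yields $m_x(C\setminus E_\sigma)=0$ for all $C\in\A_\xi$. If $\sigma\notin Z$, then exactly one child $\sigma n$ is in $Z$, and $n\in A_\xi$ because $Z\subseteq N_\eta$. In this case additivity yields $m_x(C\setminus E_\sigma)=m_x(C)$ for all $C\in\A_\xi$.

Every member of $\A_{\xi+1}$ has the form $(C\cap E_\sigma)\cup(C'\setminus E_\sigma)$ with $C,C'\in\A_\xi$. Its measure is $m_x(C)$ in the first case and $m_x(C')$ in the second. Both assertions follow for $\xi+1$.
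\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
The function $R1_{E_{\langle\rangle}}$ is in $\B_\alpha(K)$, so the set
\[B=\{x\in K:m_x(E_{\langle\rangle})>1/2\}\]
is $\bS^0_\gamma$. By Lemma \ref{Exact} and goodness, comeager many $Z\in H(N_\eta)$ satisfy the hypotheses of Lemma \ref{Solve}. For these $Z$,
\[Z\cap W_0\in B\iff\langle\rangle\in Z.\]
By Lemma \ref{Stable}(1), the set $\{Z\in H(N_\eta):\langle\rangle\in Z\}$ is therefore $\gamma$-stable. This contradicts Lemma \ref{Stable}(2).
\end{proof}

By Lemma \ref{LiftRed}, Theorem \ref{Lift} is now proved. From Lemma \ref{Kernel} we get the form of the result which we need next.

\begin{cor}\label{Sep}
Let $L$ be compact and metrizable, let $X$ be Polish, and let $\alpha<\omega_1$. Then every operator from $\B_{\alpha+1}(L)$ to $\B_\alpha(X)$ has separable kernel. \qed
\end{cor}

\section{$\B_\alpha$ versus $\B_\beta$}

In this section we prove Theorem \ref{Iso}. Corollary \ref{Sep} does not give it immediately, since an isomorphic embedding of $C(2^\omega)$ can have separable kernel: restriction to a countable dense set is an example. We will have to apply the corollary both to the embedding and to its left inverse.

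If $K\subseteq X$ is a Cantor set, then extension by zero and restriction exhibit $\B_\beta(K)$ as a complemented subspace of $\B_\beta(X)$. So under the hypothesis of the theorem there are operators
\[T\colon\B_\beta(K)\to\B_\alpha(Y)\quad\text{and}\quad S\colon\B_\alpha(Y)\to\B_\beta(K)\]
such that $ST$ is the identity. We fix these for the rest of the section.

By Fact \ref{DST}(2) and the separability of $C(K)$, there is a finer Polish topology $\tau\subseteq\bS^0_{\alpha+1}(Y)$ in which $Tf$ is continuous for every $f\in C(K)$. Every bounded $\tau$-continuous function belongs to $\B_\alpha(Y)$. (Baire and Borel classes on $Y$ always refer to the original topology.)

Let $\Omega$ be a metric compactification of $(Y,\tau)$ to which all the functions $Tf$, $f\in C(K)$, extend continuously. To get one, embed $(Y,\tau)$ in a countable product of compact intervals, including $Tf$ among the coordinates for a dense sequence of functions $f$, and take the closure. The extensions define an operator
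\[T_0\colon C(K)\to C(\Omega),\]
whose kernel we denote by $(\mu_z)_{z\in\Omega}$. Since $(Y,\tau)$ is Polish, it is $G_\delta$ in $\Omega$. So we can write
\[\Omega\setminus Y=\bigcup_nL_n,\]
where $L_0\subseteq L_1\subseteq\cdots$ are compact and possibly empty.

For $t\in K$, define $\nu_t\in M(\Omega)$ by
\[\int g\,d\nu_t=S(g\res Y)(t)\qquad(g\in C(\Omega)).\]
Since $ST$ is the identity, $T_0^*\nu_t$ is the point mass $\delta_t$. So, with $c=2/\|T\|$,
\begin{equation}\label{Far}
\|\nu_s-\nu_t\|\ge c\qquad\text{for all distinct }s,t\in K.
\end{equation}

\begin{defn}
A Borel set $A\subseteq\Omega$ is \emph{small} if $\{\nu_t\res A:t\in K\}$ is separable.
\end{defn}

By \eqref{Far}, $\Omega$ is not small. Corollary \ref{Sep} restricts where the nonseparability can come from.

\begin{lem}\label{Small}
\begin{enumerate}
\item The set $\Omega\setminus Y$ is small.
\item If $\beta<\alpha$, then every compact subset of $\Omega$ contained in $Y$ is small.
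\end{enumerate}
\end{lem}

\begin{proof}
Let $L\subseteq\Omega$ be compact and nonempty, and suppose either that $L\cap Y=\emptyset$, or that $L\subseteq Y$ and $\beta<\alpha$. Let $E_L$, $\varphi_k$ and $l_k$ be as in Fact \ref{Dug}. We claim that
\[E_Lf\res Y\in\B_\alpha(Y)\qquad\text{for all }f\in\B_{\beta+1}(L).\]
In the first case this function is bounded and $\tau$-continuous. In the second case $L$ is closed in the original topology of $Y$, and inherits the same topology from it as from $\Omega$. Since $\beta+1\le\alpha$, the preimage of an open set under $E_Lf\res Y$ is the union of a $\bS^0_{\alpha+1}$ subset of $L$ and a $\tau$-open subset of $Y\setminus L$. Both are $\bS^0_{\alpha+1}$ in $Y$, and the claim follows.

We therefore have an operator $f\mapsto S(E_Lf\res Y)$ from $\B_{\beta+1}(L)$ to $\B_\beta(K)$. Its kernel consists of the measures
\[\nu_t\res L+\sum_k\Big(\int_{\Omega\setminus L}\varphi_k\,d\nu_t\Big)\delta_{l_k}\qquad(t\in K),\]
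and it is separable by Corollary \ref{Sep}. The second summand always lies in the closed linear span of the countably many measures $\delta_{l_k}$. Hence $L$ is small.

This proves (2), and shows that each $L_n$ is small. Since $\nu_t\res L_n$ converges in norm to $\nu_t\res(\Omega\setminus Y)$ for each $t$, part (1) follows as well.
\end{proof}

\begin{lem}\label{Up}
$\beta\le\alpha$.
\end{lem}

\begin{proof}
Suppose that $\alpha<\beta$. Then $T$ restricts to an operator from $\B_{\alpha+1}(K)$ to $\B_\alpha(Y)$, with kernel $(\mu_y)_{y\in Y}$. By Corollary \ref{Sep} and Lemma \ref{Small}(1), the set
\[\{\mu_y:y\in Y\}\cup\{T_0^*(\nu_s\res(\Omega\setminus Y)):s\in K\}\]
is a separable subset of $M(K)$. Any atom of one of its members is an atom of some member of a fixed countable dense subset. Since $K$ is uncountable, some $t\in K$ is not an atom of any of these measures.

For $\nu\in M(\Omega)$ and $f\in C(K)$ we have $\int f\,d(T_0^*\nu)=\int\big(\int f\,d\mu_z\big)\,d\nu(z)$. By dominated convergence the same holds for $f=1_{\{t\}}$. Applying this to $\nu=\nu_t\res Y$, we get
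\[1=(T_0^*\nu_t)(\{t\})=T_0^*(\nu_t\res(\Omega\setminus Y))(\{t\})+\int_Y\mu_y(\{t\})\,d\nu_t(y)=0,\]
a contradiction.
\end{proof}

\begin{lem}\label{Down}
$\alpha\le\beta$.
\end{lem}

\begin{proof}
For $k\ge1$ let
\[U_{n,k}=\{z\in\Omega:0<\dist(z,L_n)<1/k\},\]
where the distance to the empty set is infinite. For each $n$, these open sets decrease to $\emptyset$ as $k$ grows. Let $k_n(t)$ be the least $k$ with $|\nu_t|(U_{n,k})<2^{-n-3}c$.

If $U$ is open, then $|\nu_t|(U)$ is the supremum of $\int g\,d\nu_t$ over a fixed countable set of continuous functions $g$, so it is a Borel function of $t$. Hence each $k_n$ is Borel. By Fact \ref{DST}(3) there is a Cantor set $P\subseteq K$ on which each $k_n$ is continuous, and so bounded by some integer $k_n^*$. The set
\[L=\{z\in\Omega:\dist(z,L_n)\ge1/k_n^*\text{ for all }n\}\]
is compact and contained in $Y$. Moreover $Y\setminus L\subseteq\bigcup_nU_{n,k_n^*}$, so
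\[|\nu_t|(Y\setminus L)\le c/4\qquad\text{for all }t\in P.\]

Suppose that $\beta<\alpha$. By Lemma \ref{Small}, the set $A=L\cup(\Omega\setminus Y)$ is small. Since $P$ is uncountable, there are distinct $s,t\in P$ with $\|\nu_s\res A-\nu_t\res A\|<c/2$. Then $\|\nu_s-\nu_t\|<c/2+c/4+c/4=c$, contradicting \eqref{Far}.
\end{proof}

Lemmas \ref{Up} and \ref{Down} together prove Theorem \ref{Iso}. \qed

\bigskip

The theorem also holds for complex scalars. If the complex space $\B_\beta(X)$ embeds as a complemented subspace of the complex space $\B_\alpha(Y)$, then the real space $\B_\beta(X)$ embeds as a complemented subspace of the real space $\B_\alpha(Y)\oplus\B_\alpha(Y)\cong\B_\alpha(Y\times2)$.

\section{Conclusion}

The countable Baire classes are thus completely distinguished by their Banach space structure. We end with three questions which our arguments do not answer.

\subsection{}

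The proof of Theorem \ref{Iso} uses the left inverse $S$ in an essential way. If $2\le\alpha<\beta<\omega_1$, can $\B_\beta[0,1]$ be isomorphic to an uncomplemented subspace of $\B_\alpha[0,1]$? By Corollary \ref{Sep}, such an embedding would have separable kernel over every Cantor subset of $[0,1]$. We do not know whether that is contradictory.

\subsection{}

The successor step of Lemma \ref{Extend} chooses among uncountably many sets, so the function which defeats an operator depends on that operator. Is there a single separable space $V$, with $C(2^\omega)\subseteq V\subseteq\B_{\alpha+1}(2^\omega)$, such that no operator from $V$ to $\B_\alpha(2^\omega)$ fixes the continuous functions?

\subsection{}

Theorem \ref{Lift} shows that any Borel lifting, for measure or for category, must use sets of every sufficiently high countable class. It does not bear directly on whether Borel liftings exist under a given set-theoretic hypothesis. It would be interesting to know whether the unboundedness can itself be used to show that they fail to exist under some natural hypothesis which makes the continuum large.

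\end{document}
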